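\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{discussion}[theorem]{Discussion}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\crit}{cr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Flops and duality preserve good reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ and $Y$ be birational regular minimal models over a discrete valuation ring of mixed characteristic. We prove, in every dimension, that $Y$ is smooth whenever $X$ is. Over a $p$-adic field, the same holds for Calabi--Yau varieties with dual abelian fibrations. We also show that the special fibres of regular minimal models of an abelian variety and of its dual have equal Betti numbers. The proofs average $p$-adic volumes over all totally ramified extensions, which allows $p$-adic integration to count the singular points of a special fibre.
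\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a discrete valuation ring of mixed characteristic $(0,p)$. A \emph{regular model} over $R$ is a regular integral scheme $X$, proper and flat over $R$. We call it \emph{minimal} if it is projective and its dualizing sheaf $\omega_{X/R}$ is nef over $R$. From relative dimension two onwards, a variety may have many regular minimal models. Can one of them be smooth while another has a singular special fibre? Our main result says that this never happens.

Recall that $X$ and $Y$ are \emph{$K$-equivalent} if some integral scheme $Z$ admits proper birational morphisms $u\colon Z\to X$ and $v\colon Z\to Y$ over the base such that $u^*\omega_{X/R}=v^*\omega_{Y/R}$ inside the rational top forms of $Z$. Flops are the basic examples.

\begin{theorem}\label{thm: flops}
Let $X$ and $Y$ be regular models over $R$. Suppose that they are $K$-equivalent, which holds if they are minimal and their generic fibres are birational. If $X$ is smooth over $R$, then so is $Y$.
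\end{theorem}

Here is some background. Koll\'ar \cite{Kol89} showed that flops of complex threefolds preserve smoothness. Liedtke and Matsumoto \cite[Section 4]{LM18} adapted his construction to smooth models of surfaces with numerically trivial canonical class in mixed characteristic. These arguments use the explicit local form of a threefold flop. Kaledin \cite{Kal00} treated certain flops of symplectic families in characteristic zero.

In arbitrary dimension the available tool is integration. If $R$ is a local ring of a smooth curve over a field of characteristic zero, then $X$ and $Y$ spread out to smooth varieties, to which the change of variables formula of Kontsevich and Denef--Loeser \cite{DL99} applies. In mixed characteristic, the theorems of Batyrev \cite{Bat99}, Wang \cite{Wan98} and Ito \cite{Ito03} compare models that are both assumed smooth. Their method cannot detect a singular point of the special fibre of a regular model, because no $R$-point passes through such a point; see \cite[Section 4]{Yas17}. We know of no earlier proof of Theorem \ref{thm: flops} in relative dimension at least three.

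The same method compares varieties that are not birational. Let $K$ be a finite extension of $\Q_p$. By a \emph{Calabi--Yau variety} we mean a smooth, proper, geometrically connected $K$-variety with trivial canonical bundle. Two of them are \emph{fibrewise dual} if they are birational to schemes $\mathcal P$ and $\mathcal Q$, respectively, such that:
\begin{itemize}
\item $\mathcal P$ is a torsor under an abelian scheme $\mathcal A$ over a smooth $K$-variety $U$;
\item $\mathcal Q$ is a torsor under $\mathcal A$ or under its dual $\mathcal A^\vee$;
\item there exist $U$-morphisms $\mathcal P\to\mathcal Q$ and $\mathcal Q\to\mathcal P$.
\end{itemize}
The last condition holds when both torsors are trivial. It also holds when $\mathcal Q$ is a multiple of $\mathcal P$ by an integer prime to the order of $\mathcal P$. In particular, an abelian variety and its dual are fibrewise dual.

\begin{theorem}\label{thm: duality}
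Let $X$ and $Y$ be regular minimal models over $\cO_K$ whose generic fibres are fibrewise dual Calabi--Yau varieties. Write $X_0$ and $Y_0$ for the special fibres.
\begin{enumerate}
\item[(a)] Over every finite extension of the residue field, $X_0$ and $Y_0$ have the same number of rational points and the same number of singular rational points. In particular, $X$ is smooth if and only if $Y$ is.
\item[(b)] Let $\ell\neq p$, and suppose that $H^j(X_{\overline K},\Q_\ell)\cong H^j(Y_{\overline K},\Q_\ell)$ as Galois modules for all $j$. Then Frobenius has the same characteristic polynomial on $H^j(\overline{X}_0,\Q_\ell)$ and on $H^j(\overline{Y}_0,\Q_\ell)$ for every $j$. This applies when the generic fibres are an abelian variety and its dual.
\end{enumerate}
\end{theorem}

The fibrations are not required to extend to the models. Part (b) is a higher-dimensional relative of the theorem of Liu, Lorenzini and Raynaud \cite{LLR04}, which compares the reduction of a genus one curve with that of its Jacobian. Their theorem allows arbitrary torsors, and Example \ref{ex: torsor} shows that this is special to curves. Part (a) bears on the question of Hassett and Tschinkel \cite{HT14} whether good reduction is a derived invariant. It does not answer that question, since we assume that regular minimal models exist and do not construct them.

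\subsection*{Outline of the proof}
Over a finite field $k$, arcs on a smooth variety take values in the single ring $k[[t]]$. In mixed characteristic we let the ring vary through the family
$$\cO_c=W(k)[[t]]\big/\big(p-[c_1]t-[c_2]t^2-\cdots\big),\qquad c=(c_1,c_2,\dots)\in k^{\mathbb N}.$$
A complete regular local ring with residue field $k$ has the form $W(k)[[z_1,\dots,z_n]]/(p-F)$. To give an arc, one may choose the $t$-adic digits of $z_1,\dots,z_n$ freely, and the equation $p=F$ then determines $c$. Thus every regular point has the same space of arcs, whether or not the special fibre is singular there.

The first step, in Section \ref{sec: mass}, shows that the uniform measure on digits is the average over $c$ of Weil's $p$-adic measures. This gives Theorem \ref{thm: mass}, which expresses numbers of critical points as averages of volumes.

The second step, in Section \ref{sec: completion}, compares volumes for one value of $c$ at a time. For flops this is a change of variables, and for dual fibrations it is Tate duality. To reach arbitrary residue fields in Theorem \ref{thm: flops}, we work over a regular base of any dimension and then spread out.

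\subsection*{Attribution and AI disclosure}
Putting a Haar measure on the totally ramified extensions of a local field is the idea behind Serre's mass formula \cite{Ser78}. Truncated valuation rings were used to compare characteristics by Krasner and by Deligne \cite{Del84}. The change of variables for a fixed field is due to Batyrev, and Lemma \ref{lem: Tate} follows Groechenig, Wyss and Ziegler \cite{GWZ20}. The use of absolute purity in Lemma \ref{lem: weights} is in the spirit of Esnault \cite{Esn06}. This paper was written by an AI model.

\section{Good reduction of minimal models: a mass formula}
\label{sec: mass}

We begin with the measures that will be averaged.

\begin{setting}\label{set: measures}
Let $\Lambda$ be $\Z$ or $\Z_p$. An \emph{arithmetic scheme} is an integral separated scheme, flat and of finite type over $\Lambda$. Let $X$ be a regular arithmetic scheme whose generic fibre has dimension $d$, and put $n=d+1$. The generic fibre is smooth, since it is regular of characteristic zero.

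Locally, $X$ is cut out in an open subset of $\mathbb A^{d+r}_\Lambda$ by a regular sequence $G=(G_1,\dots,G_r)$. The dualizing sheaf $\omega_X=\omega_{X/\Lambda}$ is then generated by the form
$$\frac{dw}{dG}=\frac{dw_1\wedge\dots\wedge dw_{d+r}}{dG_1\wedge\dots\wedge dG_r};$$
see \cite[Section 6.4]{Liu02}.

Let $L$ be a finite extension of $\Q_p$. We normalize the Haar measure so that $\cO_L$ has volume one, and the absolute value so that $|y|$ is the volume of $y\cO_L$. The set $X(\cO_L)$ is compact and open in the $L$-analytic manifold $X(L)$. The absolute values of local generators of $\omega_X$ glue to a measure on it \cite{Wei82,Yas17}. The points of a proper closed subscheme form a null set.

Let $k$ be a finite field of characteristic $p$ with $q$ elements, and put $W=W(k)$. For $x\in X(k)$, let $(S_x,\m_x)$ be the completed local ring of $X\otimes_\Lambda W$ at $x$. It is regular of dimension $n$, with residue field $k$.
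\end{setting}

\begin{setting}\label{set: rings}
For any $\rho\in tW[[t]]$, the ring $W[[t]]/(p-\rho)$ is a complete discrete valuation ring with uniformizer $t$ and residue field $k$. In it, $p$ has valuation $\ord_t\bar\rho$, where the bar denotes reduction modulo $p$. Each element has a unique expansion $\sum_{j\ge0}[a_j]t^j$ with Teichm\"uller coefficients, and we call the $a_j$ its \emph{digits}.

For a finite or infinite sequence $c=(c_1,c_2,\dots)$ in $k$, let $\cO_c$ be the ring obtained from $\rho=\sum_j[c_j]t^j$. Let $e(c)$ be the least $j$ with $c_j\ne0$. If $c\neq0$, the fraction field $L_c$ of $\cO_c$ is totally ramified of degree $e(c)$ over $W[1/p]$. The ring $\cO_c/t^{N+1}$ has $q^{N+1}$ elements and depends only on $c_1,\dots,c_N$.

We write $dc$ for the uniform probability measure on $k^{\mathbb N}$, and we discard the point $c=0$. Let $\mu_{X,c}$ be the measure on $X(\cO_c)$ from Setting \ref{set: measures}. A point of $X(\cO_c)$ that reduces to $x$ is the same thing as a local $W$-algebra map $\gamma\colon S_x\to\cO_c$. For $h\in\m_x$, put
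$$T_c(x,h)=\{\gamma\in X(\cO_c)\text{ reducing to }x\ :\ \gamma(h)\in t^2\cO_c\}.$$
\end{setting}

Fix $x$ and a regular system of parameters $z_1,\dots,z_n$ of $S_x$. The map $W[[z_1,\dots,z_n]]\to S_x$ is surjective, so $p=F(z)$ in $S_x$ for some power series $F$ with zero constant term. The ring $W[[z]]/(p-F)$ is regular of dimension $n$, and therefore
$$S_x=W[[z_1,\dots,z_n]]/(p-F).$$
We have $\bar F\neq0$ in $k[[z]]$, because $S_x/p$ has dimension $n-1$.

\begin{lemma}\label{lem: digits}
For $N\geq1$, let $J_N$ be the set of pairs $(c,\gamma)$, where $c\in k^N$ and $\gamma\colon S_x\to\cO_c/t^{N+1}$ is a local $W$-algebra map. Write $\gamma(z_i)=\sum_{j=1}^N[a_{ij}]t^j$. Then $(c,\gamma)\mapsto(a_{ij})$ is a bijection from $J_N$ to $k^{nN}$.

Moreover, put $\bar\phi_i=\sum_ja_{ij}t^j\in k[t]$. For $e\le N$, we have $e(c)=e$ if and only if $\ord_t\bar F(\bar\phi)=e$.
\end{lemma}

\begin{proof}
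Given $(a_{ij})$, put $\phi_i=\sum_j[a_{ij}]t^j\in W[t]$ and $D=W[[t]]/(p-F(\phi))$. This is one of the discrete valuation rings of Setting \ref{set: rings}, and $z_i\mapsto\phi_i$ defines a map $S_x\to D$.

Let $c_1,\dots,c_N$ be the digits of $p$ in $D$ at $t,\dots,t^N$. There is a surjection $\cO_c/t^{N+1}\to D/t^{N+1}$ fixing $t$. Both rings have $q^{N+1}$ elements, so it is an isomorphism. This produces a pair $(c,\gamma)$ with the prescribed digits.

Suppose that $(c',\gamma')$ has the same digits. Then $p=F(\phi)$ in $\cO_{c'}/t^{N+1}$. Hence there is a surjection $D/t^{N+1}\to\cO_{c'}/t^{N+1}$ fixing $t$, which is again an isomorphism. Comparing the digits of $p$ gives $c'=c$, and then $\gamma'=\gamma$.

The last assertion holds because $p$ has valuation $\ord_t\bar F(\bar\phi)$ in $D$.
\end{proof}

The next lemma computes a volume by counting solutions of congruences. All solutions are counted, including those that do not lift to $\cO_c$.

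\begin{lemma}\label{lem: count}
Fix $h\in\m_x$ and $e\geq1$. For all sufficiently large $N$, and all $c\in k^{\mathbb N}$ with $e(c)=e$,
$$\mu_{X,c}\big(T_c(x,h)\big)=q^{-d(N+1)}\cdot\#\{\gamma\colon S_x\to\cO_c/t^{N+1}\ :\ \gamma(h)\in(t^2)\},$$
where $\gamma$ runs over local $W$-algebra maps.
\end{lemma}

\begin{proof}
Both sides depend only on the $W$-algebra $\cO_c$. The field $W[1/p]$ has finitely many extensions of degree $e$ up to isomorphism. It is therefore enough to treat a single $c$. Write $\cO=\cO_c$.

Present $X$ near $x$ by polynomials $G$, as in Setting \ref{set: measures}. Let $C\subset\cO^{d+r}$ be the compact open set of points whose reduction modulo $t^2$ is a point of $X$ that lies over $x$ and kills $h$. Then $C\cap G^{-1}(0)=T_c(x,h)$. For $N\geq 1$, the set
$$C_N=C\cap G^{-1}(t^{N+1}\cO^r)$$
is a union of cosets of $t^{N+1}\cO^{d+r}$, one for each $\gamma$ counted in the statement.

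The generic fibre of $X$ is smooth, so $G$ is a submersion along $C\cap G^{-1}(0)$. By compactness, it is a submersion on $C_N$ for large $N$. Integration over the fibres \cite[Section 7.6]{Igu00} shows that the push-forward under $G$ of the Haar measure on $C$ has a locally constant density near $0$. The value of this density at $0$ is
$$\int_{C\cap G^{-1}(0)}\Big|\frac{dw}{dG}\Big|=\mu_{X,c}\big(T_c(x,h)\big).$$
So for large $N$, the volume of $C_N$ is $q^{-r(N+1)}\mu_{X,c}(T_c(x,h))$. Each coset has volume $q^{-(d+r)(N+1)}$, and the formula follows.
\end{proof}

In particular, $c\mapsto\mu_{X,c}(T_c(x,h))$ is locally constant away from $c=0$, so it can be integrated.

\begin{theorem}\label{thm: mass}
For every $x\in X(k)$ and $h\in\m_x$,
$$q^d\int\mu_{X,c}\big(T_c(x,h)\big)\,dc=\begin{cases}1&\text{if }h\in\m_x^2,\\ q^{-1}&\text{if }h\notin\m_x^2.\end{cases}$$
\end{theorem}

\begin{proof}
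Write $h\equiv\sum_i[h_i]z_i$ modulo $\m_x^2$, with $h_i\in k$. In the notation of Lemma \ref{lem: digits}, the condition $\gamma(h)\in(t^2)$ says that $\sum_ih_ia_{i1}=0$.

Fix $e$, and take $N\geq e$ as in Lemma \ref{lem: count}. Since $q^d\cdot q^{-N}\cdot q^{-d(N+1)}=q^{-nN}$, that lemma gives
$$q^d\int_{e(c)=e}\mu_{X,c}\big(T_c(x,h)\big)\,dc=q^{-nN}\cdot\#\{(c,\gamma)\in J_N\ :\ e(c)=e,\ \gamma(h)\in(t^2)\}.$$
By Lemma \ref{lem: digits}, the right side is the probability that a uniformly random element $\bar\phi=(\sum_ja_{ij}t^j)_i$ of $(tk[[t]])^n$ satisfies
$$\ord_t\bar F(\bar\phi)=e\qquad\text{and}\qquad\sum_ih_ia_{i1}=0.$$
Summing over $e\geq 1$, we obtain the probability that $\bar F(\bar\phi)\neq0$ and $\sum_ih_ia_{i1}=0$. The second event has probability $1$ if $h\in\m_x^2$, and $q^{-1}$ otherwise.

It remains to show that $\bar F(\bar\phi)=0$ has probability zero. Since $\bar F\ne0$, a suitable substitution $z_i\mapsto z_i+z_n^{m_i}$ for $i<n$ makes $\bar F(0,\dots,0,z_n)$ nonzero. Such a substitution preserves the measure on $(tk[[t]])^n$. By Weierstrass preparation, for fixed $\bar\phi_1,\dots,\bar\phi_{n-1}$ the equation $\bar F(\bar\phi)=0$ then has finitely many solutions $\bar\phi_n$. Fubini's theorem finishes the proof.
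\end{proof}

\begin{discussion}\label{disc: strategy}
Let $f\colon X\to B$ be a morphism of regular arithmetic schemes. For $b\in B(k)$ and $h\in\m_b\subset S_b$, define
$$\crit_X(b,h)=\#\{x\in X(k)\ :\ f(x)=b,\ f^*h\in\m_x^2\}.$$
This counts the critical points of $f^*h$ on the fibre $X_b$. In particular, $\crit_X(b,0)=\#X_b(k)$.

The preimage of $T_c(b,h)$ under $f$ is the disjoint union of the sets $T_c(x,f^*h)$ for $x\in X_b(k)$. Hence Theorem \ref{thm: mass} gives
\begin{equation}\label{eq: mass}
q^d\int(f_*\mu_{X,c})\big(T_c(b,h)\big)\,dc=q^{-1}\crit_X(b,0)+(1-q^{-1})\crit_X(b,h).
\end{equation}
Taking first $h=0$ and then a general $h$, we see that $d$ and the measures $f_*\mu_{X,c}$ determine all the numbers $\crit_X(b,h)$.

These numbers detect smoothness. The morphism $f$ is smooth at $x$ exactly when $S_x$ is a power series ring over $S_b$. Both rings are regular with residue field $k$, so this happens exactly when $\m_b/\m_b^2\to\m_x/\m_x^2$ is injective. Consequently, $f$ is smooth at every point of $X_b(k)$ if and only if
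\begin{equation}\label{eq: smooth}
\crit_X(b,h)=0\quad\text{for all }h\in\m_b\setminus\m_b^2.
\end{equation}
It remains to compare the measures $f_*\mu_{X,c}$ for two different models.
\end{discussion}

\section{Good reduction of minimal models: comparison of volumes}
\label{sec: completion}

We treat flops first. The following lemma is standard.

\begin{lemma}\label{lem: minimal}
Regular minimal models $X$ and $Y$ over $R$ with birational generic fibres are $K$-equivalent.
\end{lemma}

\begin{proof}
The ring $R$ is excellent, since its fraction field has characteristic zero. Let $Z$ be the normalization of the graph of the birational map, with projections $u$ and $v$. Define $K_X$, $K_Y$ and $K_Z$ by the same rational top form, and put $D=u^*K_X-v^*K_Y$.

Regular schemes have canonical singularities \cite[Corollary 2.11]{Kol13}, so $u_*D=u_*(K_Z-v^*K_Y)$ is effective. Also $-D$ is $u$-nef, because $K_Y$ is nef. The negativity lemma \cite[Section 2]{BMP23} says that these two properties make $D$ effective. By symmetry $-D$ is effective too, so $D=0$.
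\end{proof}

For regular arithmetic schemes over $B$, we define $K$-equivalence over $B$ using $\omega_X$ and $\omega_Y$.

\begin{proposition}\label{prop: critical}
Let $f\colon X\to B$ and $g\colon Y\to B$ be morphisms of regular arithmetic schemes, with $X$ and $Y$ $K$-equivalent over $B$. Then $\crit_X(b,h)=\crit_Y(b,h)$ for every finite field $k$, every $b\in B(k)$ and every $h\in\m_b$. If $\Lambda=\Z$ and $f$ is smooth, then $g$ is smooth.
\end{proposition}

\begin{proof}
Let $u\colon Z\to X$ and $v\colon Z\to Y$ realize the $K$-equivalence. Choose dense open subsets $X^\circ$, $Y^\circ$, $Z^\circ$ such that $Z^\circ=u^{-1}(X^\circ)=v^{-1}(Y^\circ)$ maps isomorphically onto $X^\circ$ and $Y^\circ$.

Fix $c\neq 0$. By the valuative criterion of properness, $u$ and $v$ induce bijections
$$X(\cO_c)\cap X^\circ(L_c)\longleftarrow Z(\cO_c)\cap Z^\circ(L_c)\longrightarrow Y(\cO_c)\cap Y^\circ(L_c).$$
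They are analytic isomorphisms, and they commute with the maps to $B(\cO_c)$. The outer two sets have null complements in $X(\cO_c)$ and $Y(\cO_c)$.

Let $z\in Z(k)$. A generator of $\omega_X$ at $u(z)$ and a generator of $\omega_Y$ at $v(z)$ differ by a unit of the local ring of $Z$ at $z$. This unit has absolute value one at every point of $Z(\cO_c)$ reducing to $z$. So the bijections carry $\mu_{X,c}$ to $\mu_{Y,c}$, and therefore $f_*\mu_{X,c}=g_*\mu_{Y,c}$. The first assertion now follows from \eqref{eq: mass}.

If $f$ is smooth, then \eqref{eq: smooth} shows that $g$ is smooth at every point with finite residue field. For $\Lambda=\Z$, every nonempty closed subset of $Y$ contains such a point. Hence the non-smooth locus of $g$ is empty.
\end{proof}

We now turn to duality. We use three theorems of Tate for a finite extension $L$ of $\Q_p$; see \cite[I.2.3, I.2.8, I.3.4]{Mil06}. Let $M$ be a finite Galois module with Cartier dual $M^D$, and let $A$ be an abelian variety over $L$. Then:
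\begin{itemize}
\item $H^2(L,M)$ is dual to $H^0(L,M^D)$;
\item $\#H^0(L,M)\cdot\#H^2(L,M)/\#H^1(L,M)$ is the absolute value in $L$ of the integer $\#M$;
\item $H^1(L,A)$ is Pontryagin dual to $A^\vee(L)$, functorially in $A$.
\end{itemize}

\begin{lemma}\label{lem: Tate}
Let $\lambda\colon A\to A^\vee$ be a polarization over $L$, of degree $\delta^2$. Let $\theta$ and $\theta'$ be nonzero invariant top forms on $A$ and $A^\vee$ with $\lambda^*\theta'=\delta\theta$. Then
$$\int_{A(L)}|\theta|=\int_{A^\vee(L)}|\theta'|.$$
\end{lemma}

\begin{proof}
Let $M=\ker\lambda$, which is its own Cartier dual. Put $m_0=\#M(L)$ and $m_1=[A^\vee(L):\lambda A(L)]$. The map $\lambda$ is an $m_0$-fold covering of $A(L)$ onto a subgroup of index $m_1$, so
$$|\delta|\int_{A(L)}|\theta|=\frac{m_0}{m_1}\int_{A^\vee(L)}|\theta'|.$$

There is an exact sequence
$$0\to A^\vee(L)/\lambda A(L)\to H^1(L,M)\to H^1(L,A)\xrightarrow{\ \lambda\ }H^1(L,A^\vee).$$
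Since $\lambda$ is symmetric, the last map is dual, up to sign, to $\lambda\colon A(L)\to A^\vee(L)$. Its kernel therefore has order $m_1$, and $\#H^1(L,M)=m_1^2$. Also $\#H^2(L,M)=m_0$. The Euler characteristic formula gives $m_0^2/m_1^2=|\delta|^2$, which proves the lemma.
\end{proof}

\begin{proposition}\label{prop: gauge}
Let $V$ and $V'$ be fibrewise dual Calabi--Yau varieties over $K$. Then there are nowhere vanishing top forms $\omega$ on $V$ and $\omega'$ on $V'$ such that
$$\int_{V(L)}|\omega|=\int_{V'(L)}|\omega'|$$
for every finite extension $L$ of $K$.
\end{proposition}

\begin{proof}
Let $U$, $\mathcal A$, $\mathcal P$ and $\mathcal Q$ be as in the definition. After shrinking $U$, we may assume that $\mathcal A$ has a polarization $\lambda$, of degree $\delta^2$, and a nowhere vanishing invariant relative top form $\theta$. If $\mathcal Q$ is a torsor under $\mathcal A$, put $\theta'=\theta$. Otherwise define $\theta'$ on $\mathcal A^\vee$ by $\lambda^*\theta'=\delta\theta$. These forms induce relative top forms on $\mathcal P$ and $\mathcal Q$.

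Let $\omega$ be a nowhere vanishing top form on $V$. As $V$ is proper and $\mathcal P$ is smooth, $\omega$ is regular on $\mathcal P$. The fibres of $\mathcal P\to U$ are proper and geometrically connected, so $\omega=\eta\wedge\theta$ for a top form $\eta$ on $U$. Define $\omega'=\eta\wedge\theta'$. It is a nonzero rational top form on $V'$.

Let $s\in U(L)$. Because of the morphisms in both directions, the fibres $\mathcal P_s$ and $\mathcal Q_s$ either both have $L$-points or both have none. In the first case they are trivial torsors, and Lemma \ref{lem: Tate} applies if the two groups are dual. In all cases,
$$\int_{\mathcal P_s(L)}|\theta|=\int_{\mathcal Q_s(L)}|\theta'|.$$
Integrate over $U(L)$ against $|\eta|$. Proper closed subvarieties are null, so we get $\int_{V'(L)}|\omega'|=\int_{V(L)}|\omega|$. This number is finite because $V(L)$ is compact.

Suppose that $\omega'$ has a pole. For a suitable $L$, its polar divisor has an $L$-point at which the support of $\dv\omega'$ is smooth. Near that point $|\omega'|$ is a positive multiple of $|w_1|^{-m}|dw|$ in local coordinates, with $m\geq1$. This has infinite integral, a contradiction. So $\omega'$ is regular, and it vanishes nowhere because the canonical bundle of $V'$ is trivial.
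\end{proof}

The next lemma recovers individual cohomology groups from point counts. It does not need the weight-monodromy conjecture.

\begin{lemma}\label{lem: weights}
Let $X$ be a regular model over $\cO_K$, and let $\ell\neq p$. The characteristic polynomial of Frobenius on each $H^j(\overline X_0,\Q_\ell)$ is determined by the zeta function of $X_0$ and the Galois modules $H^i(X_{\overline K},\Q_\ell)$, $i\geq 0$.
\end{lemma}

\begin{proof}
Let $d$ be the relative dimension, let $K^{\mathrm{nr}}$ be the maximal unramified extension of $K$, and let $X^{\mathrm{nr}}$ be the base change of $X$ to its ring of integers. Localization and proper base change give a Frobenius equivariant exact sequence, with coefficients in $\Q_\ell$:
$$H^j_{\overline X_0}(X^{\mathrm{nr}})\to H^j(\overline X_0)\to H^j(X_{K^{\mathrm{nr}}})\to H^{j+1}_{\overline X_0}(X^{\mathrm{nr}}).$$

By Gabber's absolute purity theorem \cite{Fuj02}, the relative dualizing complex of the regular scheme $X$ over $\cO_K$ is $\Q_\ell(d)[2d]$. Combined with purity for the closed point of $\Spec\cO_K$, this gives
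$$H^j_{\overline X_0}(X^{\mathrm{nr}})\cong H^{2d+2-j}(\overline X_0)^\vee(-d-1).$$
By Deligne \cite[3.3.4]{Del80}, $H^j(\overline X_0)$ has integral weights at most $j$. Hence $H^j_{\overline X_0}(X^{\mathrm{nr}})$ has weights at least $j$.

Let $\alpha$ be a Weil number of weight $w$, and let $n_j$ be its multiplicity in $H^j(\overline X_0)$. For $j<w$ we have $n_j=0$. For $j>w$, the exact sequence shows that $n_j$ is the multiplicity of $\alpha$ in $H^j(X_{K^{\mathrm{nr}}})$. By the Hochschild--Serre spectral sequence for the inertia group, this depends only on the Galois modules $H^i(X_{\overline K})$. Finally, the zeta function determines $\sum_j(-1)^jn_j$, and therefore the remaining multiplicity $n_w$.
\end{proof}

We can now prove the two theorems of the introduction.

\begin{proof}[Proof of Theorem \ref{thm: duality}]
Choose $\omega$ and $\omega'$ as in Proposition \ref{prop: gauge}. View $\omega$ as a rational section of $\omega_{X/\cO_K}$. Its divisor is nef and supported on $X_0$.

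We claim that $\dv\omega=aX_0$ for some $a\in\Q$. Let $a$ be the least rational number for which $D=aX_0-\dv\omega$ is effective. Then the support of $D$ omits a component of $X_0$. If $D\neq0$, the connectedness of $X_0$ gives a curve in $X_0$ that meets $D$ without being contained in it. This is impossible, because $-D$ is nef. In the same way, $\dv\omega'=a'Y_0$.

Take $\Lambda=\Z_p$ and $B=\Spec\cO_K$, with structure maps $f\colon X\to B$ and $g\colon Y\to B$. Let $\varpi$ be a uniformizer of $K$, and let $\mathfrak d$ generate the different of $K/\Q_p$. Then $\omega_X=\mathfrak d^{-1}\omega_{X/\cO_K}$, and likewise for $Y$.

A point of $B(\cO_c)$ is an embedding of $K$ in $L_c$. By properness, the fibres of $X(\cO_c)$ and $Y(\cO_c)$ over it are $X_K(L_c)$ and $Y_K(L_c)$. On these fibres,
$$\mu_{X,c}=|\mathfrak d|^{-1}|\varpi|^{-a}|\omega|\qquad\text{and}\qquad\mu_{Y,c}=|\mathfrak d|^{-1}|\varpi|^{-a'}|\omega'|.$$
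Proposition \ref{prop: gauge} therefore gives
$$g_*\mu_{Y,c}=|\varpi|^{a-a'}f_*\mu_{X,c}.$$

Suppose that $a>a'$. We always have $|\varpi|\leq q^{-1}$, so \eqref{eq: mass} with $h=0$ yields
$$\#Y_0(k)\le q^{-(a-a')}\,\#X_0(k)$$
for every finite extension $k$ of the residue field. Both special fibres have dimension $d$. By the Lang--Weil estimate, $\#X_0(k)=O(q^d)$, whereas $\#Y_0(k)\geq q^d/2$ for all large $k$ over which a geometric component of $Y_0$ is defined. This is a contradiction. By symmetry, $a=a'$.

Thus $f_*\mu_{X,c}=g_*\mu_{Y,c}$ for all $k$ and $c$. By Discussion \ref{disc: strategy}, $\crit_X(b,h)=\crit_Y(b,h)$ for all $b$ and $h$. The choice $h=0$ counts the $k$-points of the special fibres, and $h=\varpi$ counts their singular $k$-points. This proves (a).

Part (b) follows from (a) and Lemma \ref{lem: weights}. Its hypothesis holds for an abelian variety and its dual, because they are isogenous over $K$.
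\end{proof}

\begin{example}\label{ex: torsor}
The morphisms between $\mathcal P$ and $\mathcal Q$ cannot be omitted, already for abelian surfaces. Let $p$ be odd. Let $\mathcal E$ and $\mathcal F$ be elliptic curves over $\cO_K$, and let $\tau\in\mathcal E(\cO_K)$ have order two. The involution
$$(x,y,\sqrt\varpi)\longmapsto(x+\tau,-y,-\sqrt\varpi)$$
acts freely on $(\mathcal E\times\mathcal F)\otimes\cO_K[\sqrt\varpi]$. The quotient $Y$ is regular and its dualizing sheaf has trivial square, so $Y$ is a regular minimal model. Its special fibre is geometrically irreducible.

The generic fibre of $Y$ is a torsor under $\mathcal E_K\times F'$, where $F'$ is the quadratic twist of $\mathcal F_K$ by $\varpi$. The curve $F'$ has a minimal regular model $\mathcal F'$ of type $\mathrm I_0^*$. So $\mathcal E\times\mathcal F'$ is a regular minimal model of $\mathcal E_K\times F'$, and its special fibre has five geometric components.
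\end{example}

\begin{proof}[Proof of Theorem \ref{thm: flops}]
By Lemma \ref{lem: minimal}, we may start from a $K$-equivalence $u\colon Z\to X$, $v\colon Z\to Y$. Choose $X^\circ$, $Y^\circ$ and $Z^\circ$ as in the proof of Proposition \ref{prop: critical}. Since $Y$ is regular, it is a flat local complete intersection over $R$. Dualizing sheaves of such morphisms commute with base change.

By Popescu's theorem \cite{Pop19}, every regular local ring is a filtered colimit of regular local rings essentially of finite type over $\Z$. Hence there are such a ring $R_1$ and a local homomorphism $R_1\to R$ over which the following data are defined:
\begin{itemize}
\item a smooth proper scheme $X_1$ and a proper flat local complete intersection $Y_1$, whose base changes to $R$ are $X$ and $Y$;
\item a proper scheme $Z_1$ with morphisms $u_1$ and $v_1$ to $X_1$ and $Y_1$;
\item open subsets $X_1^\circ$, $Y_1^\circ$, $Z_1^\circ$ such that $Z_1^\circ=u_1^{-1}(X_1^\circ)=v_1^{-1}(Y_1^\circ)$ maps isomorphically onto the other two;
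\item an isomorphism $u_1^*\omega_{X_1/R_1}\cong v_1^*\omega_{Y_1/R_1}$ that restricts on $Z_1^\circ$ to the natural identification of top forms.
\end{itemize}
The domain $R_1$ has characteristic zero, since it maps to $R$.

We check that $Y_1$ is regular. By properness, it suffices to consider a point $y_1$ of the closed fibre. Choose a point $y$ of the closed fibre of $Y$ above $y_1$. Near $y_1$, the scheme $Y_1$ is cut out in some $\mathbb A^N_{R_1}$ by $r$ equations, where $r$ is its fibrewise codimension. Their images cut out the regular scheme $Y$ in codimension $r$, so they are linearly independent in the cotangent space of $\mathbb A^N_R$ at $y$. Any linear relation among them in the cotangent space of $\mathbb A^N_{R_1}$ at $y_1$ would map to a relation at $y$. Thus they are part of a regular system of parameters at $y_1$, and $Y_1$ is regular there.

Each connected component of $X_1$ or $Y_1$ is proper and flat over $R_1$, so it has nonempty base change to $R$. Hence $X_1$ and $Y_1$ are connected, and being regular they are integral. Replace $Z_1$ by the reduced closure of $Z_1^\circ$. Then $u_1$ and $v_1$ are proper birational morphisms of integral schemes.

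Write $R_1$ as a local ring of a regular affine arithmetic scheme $B$ over $\Z$. After shrinking $B$, all the data extend over $B$, with $X_B$ smooth and proper over $B$, and $Y_B$ a proper flat local complete intersection over $B$. The non-regular locus of $Y_B$ is closed, and its image in $B$ is closed and avoids $\Spec R_1$. We may therefore assume that $Y_B$ is regular.

The sheaves $\omega_{X_B}$ and $\omega_{Y_B}$ are obtained from the relative dualizing sheaves over $B$ by tensoring with the pullback of $\omega_B$. So $X_B$ and $Y_B$ are $K$-equivalent over $B$. By Proposition \ref{prop: critical}, $Y_B$ is smooth over $B$. Its base change $Y$ is therefore smooth over $R$.
\end{proof}

\end{document}
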